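\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sW}{\mathsf W}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pa}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Superpolylogarithmic Improvements for $L_p$--Ball Constrained Homogeneous Polynomial Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the maximization of a homogeneous polynomial or a multilinear form of fixed degree $d\ge3$ in $n$ variables over $L_p$--balls. The best polynomial--time approximation ratio known for these problems has been $\Omega((\log n/n)^{d/2-1})$, even for $d=3$ and $p=2$. For every $d\ge3$ and $p\in[2,\infty)$, we give a randomized polynomial--time algorithm with ratio
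$$\Omega\left(\exp\left((\log n)^{1/3}/\log\log n\right)\big/n^{d/2-1}\right),$$
which improves on the previous ratio by more than any power of $\log n$. We also show that the optimal value of the multilinear problem can be certified within a factor of $n^{d/2-1-c/\log\log n}$ in deterministic polynomial time, and that a solution of this quality can be found in quasi--polynomial time. In particular, a sum--of--squares relaxation of constant degree approximates the spectral norm of an order--$3$ tensor within $n^{1/2-c/\log\log n}$. The main tool is a rounding theorem for pseudo--expectations that adapts two techniques from additive combinatorics.

\medskip
\noindent{\bf Keywords:} Polynomial Optimization; Approximation Algorithms; Tensor Norms; Sum of Squares

\medskip
\noindent{\bf Mathematics Subject Classification:} 15A69, 90C22, 90C26, 90C59
\end{abstract}

\section{Introduction}
Maximizing a form of degree $d\ge3$ over an $L_p$--ball is a basic problem of nonconvex optimization, and includes the computation of the spectral norm of a tensor. Hou and So~\cite{HS12} proved that it is NP--hard for all $d\ge3$ and $p\in[2,\infty]$. They also gave two polynomial--time approximation algorithms: a deterministic one with ratio $\Omega((\log n)^{(d-2)/p}/n^{d/2-1})$, and a randomized one with ratio $\Omega((\log n/n)^{d/2-1})$. This extended the work of He et al.~\cite{HLZ10} and So~\cite{S11} for $p=2$ and of Khot and Naor~\cite{KN08} for $p=\infty$. The same ratios were later obtained from sphere coverings by He et al.~\cite{HHJL23} and Guan et al.~\cite{GHJL23}. Using the sum--of--squares (SoS) hierarchy, Bhattiprolu et al.~\cite{BGG17} obtained the ratio $\Omega((m/n)^{d/2-1})$ on the sphere in time $n^{O(m)}$; see also Jeronimo et al.~\cite{JWX26}. For cubic forms on the sphere and the hypercube, Hsieh et al.~\cite{HKPT24} reduced the time to $2^{O(m)}n^{O(1)}$. In polynomial time, none of these methods goes beyond $(\log n/n)^{d/2-1}$; see~\cite{G26} for a recent account. Indeed, for $d=3$ and $p=2$, no algorithm that merely queries the underlying matrix norm as a black box can do so~\cite{BGK01}. Hopkins and Tiegel~\cite{HT26} recently obtained polynomial improvements for the $2\to q$ matrix norm, but their method uses the rows of the input matrix as candidate directions, and a general tensor comes with no such list. The known SoS integrality gaps, which come from random tensors, are only about $n^{d/4-1/2}$~\cite{BGL17,HKP17}.

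In this paper, we improve the ratio for every $d\ge3$ and every finite $p\ge2$. We show that for $\log n\le\Delta\le n^{c/\log\log n}$, the ratio $\Omega(\Delta/n^{d/2-1})$ can be attained in time
$$n^{O(1)}\exp\left(O\left((\log\Delta\cdot\log\log n)^3\right)\right).$$
For comparison, the algorithm in~\cite{HKPT24} spends time exponential in $\Delta^2$ to gain a factor of $\Delta$. Our bound permits $\Delta=\exp((\log n)^{1/3}/\log\log n)$ in polynomial time. If one asks only for a certified estimate of the multilinear optimum, then $\Delta=n^{c/\log\log n}$ is possible in deterministic polynomial time. We do not reach a fixed power of $n$, and we do not treat $p=\infty$.

Let us outline the approach for $d=3$ and $p=2$. If a Gaussian vector does not already gain a factor of $\Delta$, then the tensor has small Frobenius norm. This forces any distribution on good solutions to have \emph{collisions}: two independent samples have inner product at least $\Delta^{-O(1)}$ with probability at least $\Delta^{-O(1)}/n$. For a genuine distribution, a single sample would then be a useful direction. A relaxation, however, supplies only a pseudo--expectation of constant degree, which cannot be sampled. We recover an actual direction in three stages. First, we replace points by common neighborhoods of colliding pairs, following the dependent random choice in Gowers' proof of the Balog--Szemer\'edi theorem~\cite{G98}. Second, we arrange independent copies of the pseudo--expectation on a binary tree of height $O(\log\log n)$. This produces polylogarithmically many correlated vectors while using each copy to bounded degree only. Third, we apply a sampling argument modeled on that of Croot and Sisask~\cite{CS10} to the leaves. It yields a Gaussian matrix whose top eigenvector reveals the desired direction. The last stage uses the de Finetti theorem of Brand\~ao et al.~\cite{BCY11}, and conditions on a Gaussian large deviation as in the tensor decomposition algorithms of~\cite{BKS15,MSS16}. We also use the reweighting of pseudo--expectations from~\cite{BKS17}, and the treatment of two of the modes by Grothendieck's inequality from~\cite{KN08,HS12}.

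Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:main} states the main results and derives them from a rounding theorem, which is proved in Section~\ref{sec:round}. Section~\ref{sec:concl} lists what remains open. Two auxiliary propositions are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
We fix $d\ge3$ and $p\in[2,\infty)$, and set $q=p/(p-1)$ and $r=\lceil p/2\rceil$. The positive constants $c,C$ and all implied constants depend only on $d$ and $p$, and may change from line to line. We assume that $n$ is sufficiently large. The symbol $\|\cdot\|$ denotes the Euclidean or the spectral norm, $P_V$ is the orthogonal projection onto $V$, and $\zeta$ is a standard Gaussian vector. Running times are measured in the real--number model, with spectral decompositions and Gaussian samples available.

Identify a non--zero tensor $\cA\in\R^{n^d}$ with its multilinear form; unequal dimensions can be padded with zeros. We study
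$$({\sf ML})\qquad v=\max\left\{\cA(x^1,\ldots,x^d):\|x^i\|_p\le1\mbox{ for }i=1,\ldots,d\right\}$$
and, when $\cA$ is super--symmetric,
$$({\sf HP})\qquad \max\left\{\cA(x,\ldots,x):\|x\|_p\le1\right\}.$$
By~\cite[Theorem 2]{HS12}, an algorithm with ratio $\alpha$ for $({\sf ML})$ gives one with ratio $\alpha\, d!\,d^{-d}$ for $({\sf HP})$. For even $d$, the latter ratio is \emph{relative}; i.e., objective values are measured from the minimum over the ball. We also need Grothendieck's inequality in the following form~\cite{KN12},~\cite[Proposition 3]{HS12}. For a matrix $B$ and Euclidean vectors $\alpha_j,\beta_l$,
\begin{equation}\label{eq:groth}
\sum_{j,l}B_{jl}\ip{\alpha_j,\beta_l}\le K_G\|B\|_{p\to q}\Big(\sum_j\|\alpha_j\|^p\Big)^{1/p}\Big(\sum_l\|\beta_l\|^p\Big)^{1/p}.
\end{equation}
Moreover, one can find in polynomial time $y,z$ in the unit $L_p$--ball with $y^TBz\ge c\|B\|_{p\to q}$.

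A \emph{pseudo--expectation} of degree $d_0$ on the Euclidean unit ball is a linear functional $\pE$ on polynomials of degree at most $d_0$ in $x\in\R^n$ that has $\pE[1]=1$ and is non--negative on polynomials of the forms $f^2$ and $f^2(1-\|x\|^2)$. We apply $\pE$ to several independent copies $x,y,\ldots$ of the variable by taking tensor products; $\pE_y$ acts on the copy $y$ only. We write $f\preceq g$ if $g-f$ is a sum of terms, each a square times a product of factors $1-\|x\|^2,1-\|y\|^2,\ldots$. The polynomials $g\succeq0$ are closed under sums, products and partial pseudo--expectations, and satisfy $\pE[g]\ge0$. For a polynomial matrix, $U\succeq0$ means that $U$ is a sum of terms $gVV^T$ with $g\succeq0$. This property is preserved by tensor products.

Although the number of copies will grow with $n$, every polynomial and every certificate below has degree bounded in terms of $r$ in each individual copy. We take $d_0$ to be at least twice this bound. We use freely the Cauchy--Schwarz inequality and Hurwitz's inequality $f_1\cdots f_{2m}\preceq\frac1{2m}\sum_if_i^{2m}$. For $f,g\succeq0$, a scalar $\theta\ge0$ and an integer $m\ge2$, we also have
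\begin{equation}\label{eq:elem}
f^m\succeq m\theta^{m-1}f-(m-1)\theta^m\qquad\mbox{and}\qquad \pE[f^2g]^3\le\pE[f^3]^2\,\pE[g^3].
\end{equation}
In the first inequality, the difference is $(f-\theta)^2$ times a polynomial in $f$ with non--negative coefficients. The second follows by rescaling $f$ in $2f^3+g^3-3f^2g=(f-g)^2(2f+g)\succeq0$.

Define
$$\phi(x)=x^{\otimes2r}\in\cZ=\R^{n^{2r}},\qquad k(x,y)=\ip{\phi(x),\phi(y)}=\ip{x,y}^{2r},\qquad(k*g)(x)=\pE_y[k(x,y)g(y)].$$
Note that $0\preceq k\preceq1$. A \emph{weight} is a polynomial $g(x)\succeq0$ with a certificate of degree at most $d_0/2$. Given $\Gamma\ge2$, put $\delta=\Gamma/n$, and call a weight $g$ \emph{regular} if
$$\pE[h\cdot(k*g)]\le\delta\,\pE[h]\,\pE[g]\quad\mbox{for every weight }h.$$
Regularity amounts to the positive semidefiniteness of two matrices of polynomial size. Hence it can be tested in polynomial time, and a violating $h$ can be found if there is one. An irregular weight has $\pE[g]>0$.

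Finally, a \emph{state} is a positive semidefinite matrix of trace one. Its \emph{marginals} are its partial traces, and $\ip{U}$ denotes $\tr(\rho U)$ when the state $\rho$ is understood.

\section{$L_p$--Ball Constrained Optimization and Irregular Weights}\label{sec:main}
Our main results are the following.

\begin{thm}\label{thm:search}
For any $d\ge3$ and $p\in[2,\infty)$, there is a $c>0$ such that, whenever $\log n\le\Delta\le n^{c/\log\log n}$, Problem $({\sf ML})$ has a randomized algorithm with approximation ratio $\Omega(\Delta/n^{d/2-1})$, success probability at least $1/2$, and running time $n^{O(1)}\exp(O((\log\Delta\cdot\log\log n)^3))$.
\end{thm}

\begin{coro}
For any $d\ge3$ and $p\in[2,\infty)$, Problems $({\sf ML})$ and $({\sf HP})$ have randomized polynomial--time algorithms with ratio $\Omega(\exp((\log n)^{1/3}/\log\log n)/n^{d/2-1})$. The ratio for $({\sf HP})$ is relative when $d$ is even.
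\end{coro}

\begin{thm}\label{thm:cert}
For any $d\ge3$ and $p\in[2,\infty)$, a deterministic polynomial--time algorithm computes a number $\bar v$ with
$$v\le\bar v\le n^{d/2-1-c/\log\log n}\,v.$$
For $d=3$ and $p=2$, one may take $\bar v$ to be the value of the standard SoS relaxation of $({\sf ML})$ at some constant degree.
\end{thm}

Both theorems rest on the following result, whose proof occupies Section~\ref{sec:round}.

\begin{thm}\label{thm:core}
There are constants $d_0$ and $c>0$ with the following property. Let $2\le\Gamma\le n^{c/\log\log n}$, and let $\pE$ be a pseudo--expectation of degree $d_0$ on the unit ball of $\R^n$ such that
\begin{equation}\label{eq:coll}
\pE[k(x,y)^3]\ge\frac1{\Gamma n}.
\end{equation}
Then an irregular weight exists. One can be found with probability at least $1-2^{-n}$ in time $n^{O(1)}\exp(O((\log\Gamma\cdot\log\log n)^3))$.
\end{thm}

\subsection{Base Case: Trilinear Forms}
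Let $d=3$, and let $A_1,\ldots,A_n$ be the slices of $\cA$ along its first mode. Put $\|u\|_\cA=\|\sum_iu_iA_i\|_{p\to q}$, so that $v=\max_{\|u\|_p\le1}\|u\|_\cA$. Since a vector $u$ can be completed to a solution of value $c\|u\|_\cA/\|u\|_p$, it is enough to look for a good $u$.

\step{Step 1: Rescaling the Slices.}
Let $\mathcal D$ be the set of non--negative diagonal matrices $D$ such that $y^TDy\le1$ whenever $\|y\|_p\le1$. In other words, the diagonal of $D$ has $L_{p/(p-2)}$--norm at most $1$.

\begin{prop}\label{prop:scale}
One can compute in polynomial time invertible $D,E\in\mathcal D$ and a number $\gamma>0$ such that $\gamma^2\le C\,\E\|\zeta\|_\cA^2$ and the matrices $X_i=\gamma^{-1}D^{-1/2}A_iE^{-1/2}$ satisfy
$$\sum_iX_iX_i^T\preceq I,\qquad\sum_iX_i^TX_i\preceq I.$$
\end{prop}
\begin{proof}
Put $\mathbf A=[A_1\ \cdots\ A_n]$, and let $\gamma_1$ be the least number for which
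$$\begin{bmatrix}\gamma_1D_1&\mathbf A\\ \mathbf A^T&\gamma_1 I\otimes E_1\end{bmatrix}\succeq0\quad\mbox{for some }D_1,E_1\in\mathcal D.$$
This is a convex program in $(\gamma_1D_1,\gamma_1E_1)$, and we need only solve it within a factor of two. By conic duality, $\gamma_1$ is the maximum of $\sum_{i,j,l}(A_i)_{jl}\ip{\alpha_j,\beta_{il}}$ subject to $\sum_j\|\alpha_j\|^p\le1$ and $\sum_l(\sum_i\|\beta_{il}\|^2)^{p/2}\le1$. With $\beta_l(\zeta)=\sum_i\zeta_i\beta_{il}$, this sum equals
$$\E\sum_{j,l}\Big(\sum_i\zeta_iA_i\Big)_{jl}\ip{\alpha_j,\beta_l(\zeta)}\le K_G\left(\E\|\zeta\|_\cA^2\right)^{1/2}\Big(\sum_l\E\|\beta_l(\zeta)\|^p\Big)^{1/p}\le C\left(\E\|\zeta\|_\cA^2\right)^{1/2},$$
by (\ref{eq:groth}) and the equivalence of Gaussian moments. Define $\gamma_2,D_2,E_2$ in the same way with the last two modes exchanged. Now take $D=(D_1+D_2+n^{2/p-1}I)/3$, define $E$ likewise, and set $\gamma=3\max\{\gamma_1,\gamma_2\}$.
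\end{proof}

The same duality, applied to a single matrix $B$, gives a factorization
\begin{equation}\label{eq:factor}
B=D_B^{1/2}B'E_B^{1/2}\quad\mbox{with }D_B,E_B\in\mathcal D\mbox{ and }\|B'\|\le K_G\|B\|_{p\to q}.
\end{equation}
From now on we scale $\cA$ so that $\gamma=1$. The diagonal entries of $P_V$ lie in $[0,1]$ and sum to $\dim V$, so
\begin{equation}\label{eq:gauss}
\E\|P_V\zeta\|_p^2\le C(\dim V)^{2/p}.
\end{equation}
In particular, $1\le C\,\E\|\zeta\|_\cA^2\le Cv^2n^{2/p}$, which gives $v\ge cn^{-1/p}$.

\step{Step 2: A Polynomial That Forces Collisions.}
Set
$$\Theta=\Delta^{6r},\qquad\omega=\Delta^{-19r},\qquad\Gamma=\Delta^{44r},\qquad\ell=\lfloor\log_2n\rfloor+1.$$
The Gram matrix $G=(\tr X_iX_j^T)_{i,j}$ has trace at most $n$. Let $V_0$ be the span of its eigenvectors with eigenvalue greater than $\Theta$, so that $\dim V_0\le n/\Theta$. Put $Q=I-P_{V_0}$ and
$$Y(x)=\sum_i(Qx)_iX_i,\qquad\Psi(x)=\tr\left[(Y(x)Y(x)^T)^{3r}\right].$$
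For a weight $g$ with $\pE[g]=1$, order the eigenvectors of $\pE[g\,xx^T]$ by decreasing eigenvalue. The \emph{bands} of $g$ are the subspaces $V_1,\ldots,V_\ell$, where $V_i$ is spanned by the eigenvectors with index in $[2^{i-1},2^i)$. Call a subspace $V$ \emph{light} for a vector $\xi$ if
$$\|P_V\xi\|^2\le\Delta^3(\dim V/n)^{2/p}.$$

\begin{prop}\label{prop:witness}
The following hold:
\begin{enumerate}
\item[(a)] If $\pE[\Psi]\ge\omega$, then (\ref{eq:coll}) holds.
\item[(b)] If $V_0$ is light for $\xi$, then $\|Q\xi\|^2\ge\|\xi\|^2-\Delta^{-3}$.
\item[(c)] If all bands of $g$ are light for $\xi$, then $(k*g)(\xi)\le\delta$.
\end{enumerate}
Parts (b) and (c) remain true for a vector $\xi$ of polynomials if all inequalities, including lightness, are read in the SoS sense.
\end{prop}
\begin{proof}
(a) Let $Y_i=Y(e_i)$ and $U=\sum_iY_i\otimes Y_i$. Since $Q$ is a projection, $\sum_iY_iY_i^T\preceq I$ and $\sum_iY_i^TY_i\preceq I$. Hence $\|U\|\le1$ by the Cauchy--Schwarz inequality for block rows and columns. Also, $\|U\|_F^2=\|QGQ\|_F^2\le\Theta n$. We have $\Psi(x)=\ip{W,x^{\otimes6r}}$ for the tensor $W$ with entries $\tr(Y_{i_1}Y_{i_2}^T\cdots Y_{i_{6r}}^T)$, and
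$$\|W\|_F^2=\tr\left[(UU^T)^{3r}\right]\le\Theta n.$$
Therefore $\pE[k^3]=\|\pE[x^{\otimes6r}]\|_F^2\ge\omega^2/(\Theta n)=1/(\Gamma n)$.

(b) We have $\|P_{V_0}\xi\|^2\le\Delta^3\Theta^{-2/p}\le\Delta^{-3}$.

(c) By Hurwitz's and the Cauchy--Schwarz inequalities,
$$\ip{\xi,y}^{2r}\preceq\ell^{2r-1}\sum_i\|P_{V_i}\xi\|^{2r-2}\ip{P_{V_i}\xi,y}^2.$$
The matrix $\pE[g\,xx^T]$ has trace at most $1$, so its eigenvalues on $V_i$ are at most $2^{1-i}$. Since $2r\ge p$ and $\dim V_i\le2^{i-1}\le n$, we obtain
$$(k*g)(\xi)\preceq\ell^{2r-1}\sum_i2^{1-i}\|P_{V_i}\xi\|^{2r}\preceq\ell^{2r}\Delta^{3r}/n\le\delta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:search} for $d=3$]
Let $(x^*,y^*,z^*)$ be optimal, and put $\xi=\cA(\cdot,y^*,z^*)$. Then $\xi_i=\bar y^TX_i\bar z$, where $\bar y=D^{1/2}y^*$ and $\bar z=E^{1/2}z^*$ have norm at most $1$. Hence $\|\xi\|\le1$. Moreover, $v=\|\xi\|_q\le n^{1/2-1/p}\|\xi\|$, and $\|u\|_\cA\ge|\ip{u,\xi}|$ for all $u$. It suffices to find $u\ne0$ with
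\begin{equation}\label{eq:goal}
\|u\|_\cA\ge c\,\Delta\,\|\xi\|\,n^{-1/p}\,\|u\|_p.
\end{equation}
If $\|\xi\|\le1/\Delta$, then $u=\zeta$ satisfies (\ref{eq:goal}) with constant probability. This follows from $\E\|\zeta\|_\cA^2\ge c$, the equivalence of Gaussian moments, and (\ref{eq:gauss}). Similarly, if $V$ is not light for $\xi$, then $u=P_V\zeta$ satisfies (\ref{eq:goal}) with constant probability. Our algorithm builds a list of subspaces, tries $\zeta$ and $P_V\zeta$ repeatedly for every listed $V$, and returns the best solution found. We must show that if $\|\xi\|>1/\Delta$, then some listed subspace is not light.

Start the list with $V_0$, and run the ellipsoid method~\cite{GLS93} for $n^{O(1)}$ iterations on the linear functionals $\mathcal L$ of degree $d_0$ with $\mathcal L[1]=1$. If the current center $\pE$ is not a pseudo--expectation, or if $\pE[\Psi]<\omega$, cut with a violated linear inequality. Otherwise, Proposition~\ref{prop:witness}(a) and Theorem~\ref{thm:core} provide an irregular weight $g$, which we normalize to $\pE[g]=1$, and a violating weight $h$. Add the bands of $g$ to the list and cut with
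\begin{equation}\label{eq:cut}
\mathcal L[h\cdot(\delta-k*g)]\ge0.
\end{equation}
Here $k*g$ is a fixed polynomial computed from $\pE$, and the center violates (\ref{eq:cut}).

Suppose that $\|\xi\|>1/\Delta$ and that every listed subspace is light. Proposition~\ref{prop:witness}(b) gives $\|Q\xi\|^2\ge\Delta^{-3}$, so
$$\Psi(\xi)\ge(\bar y^TY(\xi)\bar z)^{6r}=\|Q\xi\|^{12r}\ge4\omega.$$
Let $\mathcal U$ be the expectation under the uniform distribution on $[-1/n,1/n]^n$, and let $\mathcal L^*$ be the average of $\mathcal U$ and evaluation at $\xi$. Then $\mathcal L^*[\Psi]\ge2\omega$. For every cut (\ref{eq:cut}), Proposition~\ref{prop:witness}(c) gives $(k*g)(\xi)\le\delta$, while $k*g\le\|x\|^{2r}\le\delta/2$ on the cube. Hence
$$\mathcal L^*[h\cdot(\delta-k*g)]\ge\delta\,\mathcal U[h]/4.$$
The quadratic forms $f\mapsto\mathcal U[f^2]$ and $f\mapsto\mathcal U[f^2(1-\|x\|^2)]$ are positive definite with rational coefficients of polynomial length. The coefficients of $\Psi$ and $k*g$ are at most $n^{O(1)}$. It follows that a ball of radius $2^{-n^{O(1)}}$ about $\mathcal L^*$ survives every cut. This is impossible once the number of iterations is a large enough polynomial.
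\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cert} for $d=3$]
Take $\Delta=n^{c/\log\log n}$. For each of the $\ell$ powers of two $m\le n$, let
$$C_m=\left\{y:y_i^2\le m^{-2/p}\mbox{ for all }i,\ \|y\|^2\le m^{1-2/p}\right\}.$$
Each $C_m$ lies in the unit $L_p$--ball. Conversely, grouping coordinates by their rank in absolute value writes any point of that ball as a sum of one point from each $C_m$.

Consider pseudo--expectations of a large constant degree on $(y,z)\in C_m\times C_{m'}$; i.e., normalized functionals that are non--negative on squares times products of the defining constraints. In this proof, $\preceq$ refers to those constraints. Put $\xi=\cA(\cdot,y,z)$, and let $\Upsilon^2$ be the maximum of $\pE\|\xi\|^2$ over all such functionals and all $m,m'$. This quantity is computed by semidefinite programming, and $v\le\ell^2n^{1/2-1/p}\Upsilon$. We claim that
\begin{equation}\label{eq:ups}
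\Upsilon\le Cn^{1/p}v/\Delta.
\end{equation}
This proves the theorem with $\bar v=\ell^2n^{1/2-1/p}\Upsilon$, after decreasing $c$. For $p=2$, the set $C_1$ is the unit ball, so the value of the standard relaxation is at most $\Upsilon$.

By linear programming duality in the variables $y_i^2$, we have $y^TD'y\preceq1$ for all $D'\in\mathcal D$, and similarly for $z$. Thus $\bar y=D^{1/2}y$ and $\bar z=E^{1/2}z$ satisfy $\|\bar y\|^2,\|\bar z\|^2\preceq1$, and $\|\xi\|^2\preceq1$. In particular $\Upsilon\le1$, which proves (\ref{eq:ups}) if $v\ge\Delta n^{-1/p}$.

Now let $v<\Delta n^{-1/p}$. Since $v\ge cn^{-1/p}$, it suffices to rule out $\pE\|\xi\|^2>\Delta^{-2}$. By (\ref{eq:factor}), $\ip{u,\xi}^2\preceq Cv^2\|u\|_p^2$ for every $u\in\R^n$. Averaging over $u=P_V\zeta$ and using (\ref{eq:gauss}), we see that every subspace is light for $\xi$ in the SoS sense. By Proposition~\ref{prop:witness}(c), every weight is then regular for the pseudo--expectation that $\pE$ induces on $\xi$.

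On the other hand, $\pE\|Q\xi\|^2\ge\Delta^{-3}$. Put $Z=Y(\xi)Y(\xi)^T$. Then $\bar y^TZ\bar y\succeq\|Q\xi\|^4$, so $\pE[\bar y^TZ\bar y]\ge\theta:=\Delta^{-6}$. The first inequality in (\ref{eq:elem}) holds for the matrix $Z$ by the same factorization. Hence
$$\pE[\Psi(\xi)]\ge\pE[\bar y^TZ^{3r}\bar y]\ge3r\theta^{3r}-(3r-1)\theta^{3r}\ge\omega.$$
Proposition~\ref{prop:witness}(a) and Theorem~\ref{thm:core} now give an irregular weight, a contradiction.
\end{proof}

\subsection{General Case: Multilinear Forms}
Take a Hadamard matrix of order between $n$ and $2n$, keep $n$ of its columns, and let $\mathcal N$ be the set of resulting rows, scaled by $n^{-1/p}$. These vectors have unit $L_p$--norm. Since the columns are orthogonal,
$$\max_{u\in\mathcal N}|\ip{u,\xi}|\ge n^{-1/p}\|\xi\|\ge n^{-1/2}\|\xi\|_q\quad\mbox{for all }\xi\in\R^n.$$
Substitute vectors from $\mathcal N$ into the first $d-3$ modes in all possible ways. The largest optimal value among the resulting trilinear problems lies between $n^{-(d-3)/2}v$ and $v$. Theorems~\ref{thm:search} and~\ref{thm:cert} therefore follow from the case $d=3$.

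\section{Finding an Irregular Weight}\label{sec:round}
In this section we prove Theorem~\ref{thm:core}. Set
$$t=\lceil12\log_2\log n\rceil,\quad K=2^t,\quad\eta=\Gamma^{-60},\quad\Lambda_0=\eta^{-2t-6},\quad\Lambda=16\Lambda_0^3,\quad L=\lceil8\log\Lambda\rceil.$$
Then $K\le\Lambda\le e^L$ and $L=O(\log\Gamma\cdot\log\log n)$. We choose the constant $c$ in the theorem so that $\Lambda^{100}\le n$. In particular, $L\le\log n$ and $\delta\le\Lambda^{-99}$.

The algorithm first tests the weight $1$ and the weights $g_0,\ldots,g_{t-1}$ defined in Step 2, and stops if one of them is irregular. We may thus assume that they are all regular.

Write $f\sqsubseteq g$ if $\pE[h(g-f)]\ge0$ for all $h\succeq0$ within our degree bound, where $h$ may involve any of the copies. A regular weight $g$ satisfies $k*g\sqsubseteq\delta\,\pE[g]$, as one sees by first integrating out the other copies from $h$. In particular,
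\begin{equation}\label{eq:deg}
\pE_y[k(x,y)]\sqsubseteq\delta.
\end{equation}
Let $M=\pE[\phi\phi^T]$. For $f=\ip{u,\phi}$, we have
$$\|Mu\|^2=\pE[f(x)f(y)k(x,y)]\le\pE[f(x)^2k(x,y)]\le\delta\,u^TMu.$$
Together with $\tr M\le1$, this gives
\begin{equation}\label{eq:M}
M\preceq\delta I,\qquad\|M\|_F^2\le\delta.
\end{equation}

\subsection{A Tree of Colliding Pairs}
\step{Step 1: Common Neighborhoods.}
For a pair $a=(x,x')$ of independent copies, write $\pa f=\delta^{-1}\pE[f(a)]$, and define
$$w(a)=\delta^{-1}\pE_y[k(x,y)k(x',y)\phi(y)],\qquad\chi(a)=\delta^{-1}\pE_y[k(x,y)k(x',y)],\qquad m_0=\|w\|^2.$$

\begin{prop}\label{prop:w}
The following hold:
\begin{enumerate}
\item[(a)] $m_0\sqsubseteq1$, $\pa{m_0^2}\le1$ and $\pa{m_0^3}\le1$.
\item[(b)] $\pa{\ip{u,w}^s}\le\pE[\ip{u,\phi}^s]$ for $s\in\{2,4\}$ and $u\in\cZ$.
\item[(c)] $\pa{m_0^2\chi}\ge\Gamma^{-20}$.
\end{enumerate}
\end{prop}
\begin{proof}
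From $k\preceq1$ and (\ref{eq:deg}), we get $m_0\preceq\chi^2$, $0\preceq\chi\sqsubseteq1$ and $\pa\chi\le1$. This proves (a).

For (b), let $f=\ip{u,\phi}$. Expand $\ip{u,w}^s$ using $s$ copies of $y$ and apply Hurwitz's inequality to obtain
$$\ip{u,w}^s\preceq\chi^{s-1}\,\delta^{-1}\pE_y[f(y)^sk(x,y)k(x',y)].$$
Now use $\chi\sqsubseteq1$, and integrate out $x$ and $x'$ by (\ref{eq:deg}).

For (c), put $b=\ip{w,\phi(x)}=\delta^{-1}\pE_y[k(x,y)^2k(x',y)]$. Then $0\preceq b\preceq\chi$ and $b^2\preceq m_0$. With $U(x')=\pE_y[k(x',y)\phi(y)^{\otimes2}]$, we have $\pE[k^3]=\pE\ip{\phi(x')^{\otimes2},U(x')}$. Hence, by the Cauchy--Schwarz inequality and (\ref{eq:coll}),
$$\pa{k(x,x')b}=\delta^{-2}\pE\|U\|^2\ge\delta^{-2}\pE[k^3]^2\ge\theta:=\Gamma^{-4}.$$
Since $\pa k\le1$, (\ref{eq:elem}) gives $\pa{m_0^2\chi}\ge\pa{kb^5}\ge5\theta^5-4\theta^5=\Gamma^{-20}$.
\end{proof}

\step{Step 2: Power Iteration.}
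Let $\Phi(a)=\phi(x)\otimes\phi(x')$. For $\tilde a=(y,y')$, put
$$\kappa(a,\tilde a)=\ip{\Phi(a),\Phi(\tilde a)}=k(x,y)k(x',y'),\qquad(\cK f)(a)=\delta^{-2}\pE_{\tilde a}[\kappa(a,\tilde a)f(\tilde a)].$$
The form $\pa{f\,\cK f'}=\delta^{-3}\ip{\pE[f\Phi],\pE[f'\Phi]}$ is positive semidefinite. Since $\pE[\Phi\Phi^T]=M\otimes M\preceq\delta^2I$, we also have $\pa{(\cK f)^2}\le\pa{f\,\cK f}$. For $s=0,\ldots,t$, define
$$\lambda_s=\pa{m_s^2\,\cK(m_s^2)}^{1/2},\qquad m_{s+1}=\cK(m_s^2)/\lambda_s,\qquad g_s=\pE_{x'}[m_s^2].$$

\begin{prop}\label{prop:power}
For $0\le s\le t$, we have $\lambda_s\ge\eta$ and $0\preceq m_s\sqsubseteq1/\eta$. Moreover, $\eta^2\le\pa{m_t^2}\le1$.
\end{prop}
\begin{proof}
Since $\chi=\delta^{-1}\ip{M,\Phi}$, Proposition~\ref{prop:w}(c) and (\ref{eq:M}) give
$$\Gamma^{-20}\le\delta^{-2}\|M\|_F\,\|\pE[m_0^2\Phi]\|\le\lambda_0.$$
Whenever $\lambda_s>0$, we have $m_{s+1}\succeq0$, $\pa{m_{s+1}^2}\le1$ and $\pa{m_s^2m_{s+1}}=\lambda_s$. The Cauchy--Schwarz inequality for the above form and the second inequality in (\ref{eq:elem}) give, respectively,
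$$\pa{m_{s+1}^3}\le\lambda_{s+1}\qquad\mbox{and}\qquad\lambda_s^3\le\pa{m_s^3}^2\pa{m_{s+1}^3}.$$
Thus $\pa{m_1^3}\ge\lambda_0^3\ge\eta$, and by induction $\pa{m_{s+1}^3}\ge\pa{m_s^3}$ for $s\ge1$. It follows that $\lambda_s\ge\pa{m_s^3}\ge\eta$ for $s\ge1$.

For $s<t$, the regularity of $g_s$ yields
$$m_{s+1}\preceq\frac{(k*g_s)(x)}{\delta^2\lambda_s}\sqsubseteq\frac{\pa{m_s^2}}{\lambda_s}\le\frac1\eta.$$
Finally, $\eta\le\pa{m_t^3}\le\pa{m_t^2}/\eta$.
\end{proof}

\step{Step 3: The Tree.}
Take a complete binary tree of height $t$ with leaves $1,\ldots,K$. Attach an independent pair $a_\nu$ to each vertex $\nu$, and write $w_i=w(a_i)$ for a leaf $i$. If $\nu^+$ denotes the parent of $\nu$ and $s(\nu)$ its height, define
$$\Omega=\delta^{-1}\prod_{\nu\ne{\rm root}}\frac{\kappa(a_\nu,a_{\nu^+})}{\delta^2\lambda_{s(\nu)}}.$$
Give each leaf the factor $m_0^2=\|w_i\|^4$. Integrating out a child of $\nu$ and all its descendants then leaves the factor $m_{s(\nu)}(a_\nu)$. In particular, $\pE[\Omega\prod_i\|w_i\|^4]=\pa{m_t^2}$. Set
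$$\hE[f]=\frac{\pE[\Omega f]}{\pa{m_t^2}},\qquad\sigma=\hE\Big[\bigotimes_{i=1}^K\|w_i\|^2w_iw_i^T\Big].$$
Then $\sigma$ is a state on $\cZ^{\otimes K}$.

We also join two such trees by an edge between their roots; i.e., we replace $\Omega$ by $\Omega\Omega'\kappa(a_{\rm root},a'_{\rm root})/\delta$. The normalizing constant is now $\lambda_t^2$, and we obtain a state $\sigma'$ on $\cZ^{\otimes K}\otimes\cZ^{\otimes K}$.

\begin{prop}\label{prop:tree}
The following hold:
\begin{enumerate}
\item[(a)] $\sigma'\preceq\delta^{-1}\eta^{-2}\,\sigma\otimes\sigma$.
\item[(b)] Every one--leaf marginal of $\sigma$ or $\sigma'$ has norm at most $\Lambda_0\delta$. Moreover, for every leaf $i$ and $u\in\cZ$,
$$\hE\Big[\ip{u,w_i}^4\prod_{l\ne i}\|w_l\|^4\Big]\le\Lambda_0\,\pE[\ip{u,\phi}^4].$$
\item[(c)] The marginal $\tau$ of $\sigma$ or $\sigma'$ on a non--empty set $S$ of leaves satisfies $(\tr\tau^{1/2})^2\le\Lambda_0^{|S|}/\delta$.
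\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from $\kappa\preceq1$ and Proposition~\ref{prop:power}.

For the rest, let $\mathcal S$ be the subtree formed by the paths from $S$ to the roots, together with the joining edge in the case of $\sigma'$. It has $h\le t|S|+1$ edges. Integrating out the other vertices leaves at most $h+2$ factors $m_s\sqsubseteq1/\eta$. The edges of $\mathcal S$ carry at most $h$ factors $1/\lambda_s\le1/\eta$, and the normalizing constant is at least $\eta^2$. Therefore, if $f\succeq0$ depends only on $(a_i)_{i\in S}$, then the normalized value of $f\prod_{i\notin S}\|w_i\|^4$ is at most
\begin{equation}\label{eq:dom}
\Lambda_0^{|S|}\,\delta^{-1-2h}\,\pE\Big[f\prod_{\nu\nu'\in\mathcal S}\kappa(a_\nu,a_{\nu'})\Big].
\end{equation}
If $|S|=1$, then $\mathcal S$ is a path. Integrating from its far end by (\ref{eq:deg}) bounds (\ref{eq:dom}) by $\Lambda_0\pa f$. Part (b) now follows from Proposition~\ref{prop:w}(a),(b) and (\ref{eq:M}).

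For (c), we use the fact that $\kappa$ factors over the two members of each pair. Let $\mathcal P$ be the space of polynomials that are forms of degree $2r$ in each $x_i$, $i\in S$. Equip it with the inner product
$$\ip{f,f'}=\delta^{-h}\,\pE\Big[ff'\prod_{\nu\nu'\in\mathcal S}k(x_\nu,x_{\nu'})\Big],$$
and quotient out null vectors. For new copies $\mathbf y=(y_i)_{i\in S}$, put
$$\phi_{\mathbf y}=\bigotimes_{i\in S}\phi(y_i),\qquad f_{\mathbf y}=\prod_{i\in S}k(x_i,y_i)\in\mathcal P,\qquad J=\delta^{-|S|}\,\pE_{\mathbf y}\left[\phi_{\mathbf y}(f_{\mathbf y}\otimes f_{\mathbf y})^T\right].$$
The matrix $J$ represents the polynomial $\bigotimes_{i\in S}w_i$, with one factor $\mathcal P$ for the variables $x_i$ and one for the variables $x_i'$. Hence (\ref{eq:dom}) and $\|w_i\|^2\sqsubseteq1$ give $\tau\preceq\Lambda_0^{|S|}\delta^{-1}JJ^T$. It remains to show that $J$ has nuclear norm at most $1$.

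Let $U:\cZ^{\otimes S}\to\mathcal P\otimes\mathcal P$ be a contraction, and view $B=U\phi_{\mathbf y}$ as a matrix on $\mathcal P$. Then $\|B\|_F^2\preceq1$, and so
$$2f_{\mathbf y}^TBf_{\mathbf y}\preceq\|f_{\mathbf y}\|^2+\|Bf_{\mathbf y}\|^2\preceq2\|f_{\mathbf y}\|^2.$$
Using $k^2\preceq k$, we obtain
$$\tr(UJ)\le\delta^{-|S|}\,\pE\|f_{\mathbf y}\|^2\le\delta^{-|S|-h}\,\pE\Big[\prod_{i\in S}k(x_i,y_i)\prod_{\nu\nu'\in\mathcal S}k(x_\nu,x_{\nu'})\Big]\le1.$$
The last step applies (\ref{eq:deg}) once for each edge of a tree with $|S|+h$ edges.
\end{proof}

\subsection{From the Tree to a Direction}
\step{Step 4: A Sampling Estimate.}
Let $\tau_2$ be the marginal of $\sigma'$ on leaf $i$ of the first tree and leaf $i$ of the second. By symmetry, it does not depend on $i$. Let $\Pi$ be the spectral projection of $\tau_2$ for the eigenvalues that are at least $\theta=\delta/(16\Lambda_0^2)$. The remaining eigenvalues sum to at most $\theta^{1/2}\tr\tau_2^{1/2}$, so Proposition~\ref{prop:tree}(c) gives
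\begin{equation}\label{eq:accept}
\tr(\Pi\tau_2)\ge3/4.
\end{equation}
For $w\in\cZ$, define $T(w)=(w\otimes I)^T\Pi(w\otimes I)$. For a state $\tau$ on $\cZ$, define $B_\tau\succeq0$ by $w^TB_\tau w=\tr(T(w)\tau)$. Since $\Pi\preceq\tau_2/\theta$, Proposition~\ref{prop:tree}(b) gives
\begin{equation}\label{eq:B}
\tr B_\tau\le\Lambda\qquad\mbox{and}\qquad\tr\left(\Pi(\sigma_{\{i\}}\otimes\tau)\right)\le\Lambda^2\delta,
\end{equation}
where $\sigma_S$ denotes the marginal of $\sigma$ on $S$. Moreover, as polynomial matrices in $w$,
\begin{equation}\label{eq:T}
0\preceq T(w)\preceq\|w\|^2I,\qquad T(w)^2\preceq\|w\|^2T(w).
\end{equation}
The last inequality follows from $\Pi^2=\Pi$ and $ww^T\preceq\|w\|^2I$.

A \emph{slot} is a copy of $\R^K\otimes\cZ$, whose first factor holds the label of a leaf. A state on several slots is \emph{admissible} if it is invariant under permutations of the slots, block diagonal with respect to the labels, and supported on distinct labels. An example is the state $\rho_0$ on $K$ slots obtained by listing the leaves of $\sigma$, with their labels, in uniformly random order.

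Put $j=L^2$ and $\beta=1/L$, and call a group of $j+1$ slots a \emph{block}. Let $F$ be the following polynomial matrix on one block. It is block diagonal with respect to the labels and vanishes on repeated labels. On distinct labels $S=(i_0,\ldots,i_j)$, it equals
$$F^S=\Big(\prod_{i\notin S}\|w_i\|^2\Big)\;T(w_{i_0})\otimes\bigotimes_{l=1}^j\left(\|w_{i_l}\|^2I+\beta T(w_{i_l})\right).$$
Expand the entries of $F$ in an orthonormal basis for the positive semidefinite form $(f,f')\mapsto\hE[ff']$. This gives real symmetric matrices $F_1,F_2,\ldots$, for which
$$\sN:=\sum_\iota F_\iota^2=\hE[F^2],\qquad\sW:=\sum_\iota F_\iota\otimes F_\iota=\hE[F\otimes F].$$
The next proposition shows that the variance $\sN$ on one block is comparable to the covariance $\sW$ between two blocks.

\begin{prop}\label{prop:sample}
Let $\lambda_*=\delta e^L/\Lambda$. Then $\|\sN\|\le e^{2L}\lambda_*$, and every admissible state on at least two blocks satisfies
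$$\ip\sW\le\ip\sN\le500\ip\sW+\lambda_*/2.$$
Moreover, $\ip\sW\ge\lambda_*$ in the state $\rho_0$.
\end{prop}
\begin{proof}
Let $\rho$ be an admissible state on $2j+2$ slots. In the state $\sigma\otimes\rho$, read the labels. For each slot, measure $\{\Pi,I-\Pi\}$ on the leaf of $\sigma$ that bears its label together with the factor $\cZ$ of that slot. These measurements act on disjoint factors. They therefore define ordinary exchangeable random variables $\epsilon_0,\ldots,\epsilon_j,\epsilon_0',\ldots,\epsilon_j'\in\{0,1\}$, where $1$ stands for $\Pi$. Let $\alpha$ be their average. By (\ref{eq:B}), $\E[\alpha]=\E[\epsilon_0]\le\Lambda^2\delta$. By the definition of $F$ and (\ref{eq:T}),
$$\ip\sW=\E\Big[\epsilon_0\epsilon_0'\prod_{l=1}^j(1+\beta\epsilon_l)(1+\beta\epsilon_l')\Big],\qquad\ip\sN\le\E\Big[\epsilon_0\prod_{l=1}^j\left(1+(2\beta+\beta^2)\epsilon_l\right)\Big].$$
The second bound and the bound on $\E[\epsilon_0]$ hold for any state on one block with given distinct labels. Hence $\|\sN\|\le e^{2L+1}\Lambda^2\delta\le e^{2L}\lambda_*$.

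Now condition on $\alpha$. Maclaurin's inequality for sampling without replacement gives
$$\ip\sN\le\E\left[\alpha\left(1+(2\beta+\beta^2)\alpha\right)^j\right]\le\E\left[\alpha e^{2L\alpha+1}\right].$$
If $\alpha\ge1/8$, then $\epsilon_0=\epsilon_0'=1$ with conditional probability at least $\alpha/16$. In that event, the product in the formula for $\ip\sW$ is at least $(1+\beta)^{2j\alpha-2}\ge e^{2L\alpha-1}/4$. Thus
\begin{equation}\label{eq:signal}
\ip\sW\ge\frac1{64e}\,\E\left[\alpha e^{2L\alpha}\mathbf 1_{\alpha\ge1/8}\right],
\end{equation}
and so
$$\ip\sN\le64e^2\ip\sW+e^{L/4+1}\Lambda^2\delta\le500\ip\sW+\lambda_*/2.$$
The bound $\ip\sW\le\ip\sN$ follows from $2\sW\preceq\sN\otimes I+I\otimes\sN$.

For $\rho_0$, the experiment consists of measuring $\sigma\otimes\sigma$ on $2j+2$ random pairs of equally labeled leaves. Performed on $\sigma'$ instead, it would have $\E[\alpha]\ge3/4$ by (\ref{eq:accept}), and hence $\Pr(\alpha\ge1/2)\ge1/2$. By Proposition~\ref{prop:tree}(a), the actual experiment has $\Pr(\alpha\ge1/2)\ge\delta\eta^2/2$. Now (\ref{eq:signal}) gives $\ip\sW\ge\lambda_*$.
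\end{proof}

\step{Step 5: Rounding.}
We need two further results. The first turns the comparison between $\sN$ and $\sW$ into an actual vector; it is proved in Appendix~\ref{app:gauss}.

\begin{prop}\label{prop:gauss}
For each $A\ge1$ there is a constant $C_A$ with the following property. Let $F_\iota$ be real symmetric $R\times R$ matrices, and put $\sN=\sum_\iota F_\iota^2$ and $\sW=\sum_\iota F_\iota\otimes F_\iota$. Suppose that for some $\lambda>0$ and $B\ge C_A\log^3(2R)$, there is a permutation--invariant state on $(\R^R)^{\otimes B}$ with
$$\ip\sW\ge\lambda,\qquad\ip\sN\le A\lambda,\qquad\ip{\sN\otimes\sN}\le A\lambda^2.$$
Then, given only $\sW$, one can find a unit vector $y$ with $\sum_\iota(y^TF_\iota y)^2\ge\lambda/16$, with probability at least $1/2$, in time $(2R)^{C_A}$.
\end{prop}

The second replaces the space of a block, whose dimension is $n^{\Theta(j)}$, by a much smaller one. It is proved in Appendix~\ref{app:compress}.

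\begin{prop}\label{prop:compress}
The space of a block has a subspace $H=\bigoplus_SH_S$, where $S$ ranges over tuples of distinct labels, such that $R=\dim H\le ne^{O(L^3)}$ and $\ip{I-P_H}\le e^{-10L^2}$ in the state $\rho_0$. In time $n^{O(1)}e^{O(L^3)}$, one can compute an implicit orthonormal basis of $H$, the compression of $\sW$ to $H\otimes H$, and the matrix $B_\tau$ for any one--leaf marginal $\tau$ of a given unit vector in some $H_S$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:core}]
We first exhibit a state that meets the hypotheses of Proposition~\ref{prop:gauss}. This state is used only in the analysis. Starting from $\rho_0$, let $\mu_i=\ip\sN_{\rho_i}$, and define
$$\rho_{i+1}=\mu_i^{-1}\tr_1[(\sN\otimes I)\rho_i],$$
where $\tr_1$ removes the first block. Each $\rho_i$ is admissible, and $\mu_{i+1}\mu_i=\ip{\sN\otimes\sN}_{\rho_i}$. Stop at the first $i$ with $\mu_{i+1}\le2\mu_i$. Since $2^i\lambda_*\le\mu_i\le e^{2L}\lambda_*$, we have $i\le3L$. Put $\mu=\mu_i\ge\lambda_*$. By Proposition~\ref{prop:sample}, the state $\rho_i$ satisfies
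\begin{equation}\label{eq:state}
\ip\sN=\mu,\qquad\ip{\sN\otimes\sN}\le2\mu^2,\qquad\ip\sW\ge\mu/1000.
\end{equation}
Each step multiplies the state by at most $\|\sN\|/\lambda_*\le e^{2L}$ in the semidefinite order. Hence $\ip{I-P_H}\le e^{-4L^2}$ in $\rho_i$.

Let $A=10^8$, and keep $B=\lceil C_A\log^3(2R)\rceil=O(\log^9n)$ blocks of $\rho_i$. There are enough slots, because
$$(3L+B+2)(j+1)=O(\log^{11}n)\le K.$$
Project this state onto $H^{\otimes B}$ and renormalize. This changes it by at most $2(Be^{-4L^2})^{1/2}\le e^{-L^2}$ in trace norm. Since $\|\sW\|\le\|\sN\|\le e^{2L}\mu$, each relation in (\ref{eq:state}) survives up to a factor of two. Also, $\sum_\iota(P_HF_\iota P_H)^2\preceq P_H\sN P_H$. Thus Proposition~\ref{prop:gauss} applies to the compressions of the $F_\iota$ to $H$, with $\lambda=\mu/2000$. It returns a unit vector $y\in H$ with
$$\hE[(y^TFy)^2]\ge c\lambda_*.$$

Since $F$ is block diagonal, convexity shows that some normalized component $y_S\in H_S$ satisfies the same inequality. Let $S=(i_0,\ldots,i_j)$, and let $\tau$ be the marginal of $y_Sy_S^T$ on its first factor. By (\ref{eq:T}),
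$$0\preceq y_S^TF^Sy_S\preceq e^L\,(w_{i_0}^TB_\tau w_{i_0})\prod_{i\ne i_0}\|w_i\|^2.$$
Write $B_\tau=\sum_ub_uuu^T$ with orthonormal eigenvectors $u$. By (\ref{eq:B}), $\sum_ub_u\le\Lambda$, and so $(w^TB_\tau w)^2\preceq\Lambda\sum_ub_u\ip{u,w}^4$. Proposition~\ref{prop:tree}(b) now shows that some eigenvector $u$ satisfies $c\lambda_*\le e^{2L}\Lambda^3\,\pE[\ip{u,\phi}^4]$. Therefore
$$\pE[\ip{u,\phi}^4]\ge c\,\delta\Lambda^{-13}.$$

Take $g=\ip{u,\phi}^2$. Then $\pE[g]\le\delta$ by (\ref{eq:M}). Using $k\succeq k^2$ and $\delta\le\Lambda^{-99}$, we obtain
$$\pE[g\cdot(k*g)]\ge\left\|\pE[g\,\phi\phi^T]\right\|_F^2\ge\pE[\ip{u,\phi}^4]^2\ge c\,\delta^2\Lambda^{-26}>\delta^3\ge\delta\,\pE[g]^2.$$
Thus $g$ is irregular. The algorithm tests $\ip{u,\phi}^2$ for every $S$ and every eigenvector $u$, and repeats the randomized step $n$ times. Its running time is $n^{O(1)}e^{O(L^3)}$, as required.
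\end{proof}

\section{Conclusion}\label{sec:concl}
We have shown that the ratio $(\log n/n)^{d/2-1}$ is not the limit of polynomial--time algorithms for any $d\ge3$ and $p\in[2,\infty)$. For the sphere, the natural goal is to approximate within $n^{d/4-1/2}$ up to logarithmic factors, which would match the SoS gaps for random tensors. We fall short of this goal, and even a gain of $n^\varepsilon$ for a fixed $\varepsilon>0$ remains open. Our argument needs polylogarithmically many leaves and loses a power of $\Gamma$ at each level of the tree, which accounts for the factor $\log\log n$ in the exponent. The gap between Theorems~\ref{thm:search} and~\ref{thm:cert} comes from the dimension $ne^{O(L^3)}$ of the Gaussian matrix. Finally, Theorem~\ref{thm:core} does not involve the $L_p$--norm, but our reduction to it needs $2r\ge p$. It would be interesting to find a reduction that also covers the hypercube.

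\section*{Appendix}
\appendix
\section{Proof of Proposition \ref{prop:gauss}}\label{app:gauss}
We use two known results. The first is the de Finetti theorem of Brand\~ao et al.~\cite[Corollary 2]{BCY11} for the one--way LOCC norm, specialized to product measurements. If $\rho_{12}$ is a two--factor marginal of a permutation--invariant state on $(\mathbb C^R)^{\otimes B}$, then there is a convex combination $\tau$ of pure product states such that
\begin{equation}\label{eq:bcy}
|\tr((U\otimes U)(\rho_{12}-\tau))|\le C\|U\|^2\sqrt{\log(2R)/B}\quad\mbox{for all Hermitian }U.
\end{equation}
The second is the bound for Gaussian matrix series~\cite{T12}: for symmetric $R\times R$ matrices $U_\iota$,
\begin{equation}\label{eq:nck}
\E\Big\|\sum_\iota\zeta_\iota U_\iota\Big\|^2\le C\Big\|\sum_\iota U_\iota^2\Big\|\log(2R).
\end{equation}

\step{Truncation.} Let $\theta=64A^2\lambda$, and let $P$ be the spectral projection of $\sN$ for $[0,\theta]$. Put $P'=I-P$ and $\bar F_\iota=PF_\iota P$. Then $\sum_\iota\bar F_\iota^2\preceq P\sN P$, which is bounded by both $\sN$ and $\theta I$. Note that $F_\iota-\bar F_\iota=P'F_\iota+PF_\iota P'$. For symmetric $U_\iota$ with $\sum_\iota U_\iota^2\preceq\sN$, we apply the Cauchy--Schwarz inequality to each of these two terms, grouping $P'$ with $U_\iota$. Since $P'\preceq\sN/\theta$, this gives
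$$\Big|\sum_\iota\ip{(F_\iota-\bar F_\iota)\otimes U_\iota}\Big|\le2\sqrt{\ip\sN\ip{P'\otimes\sN}}\le2\sqrt{A\lambda\cdot A\lambda^2/\theta}=\lambda/4.$$
Use this first with $U_\iota=F_\iota$, and then with $U_\iota=\bar F_\iota$ and the two factors exchanged. We obtain $\sum_\iota\ip{\bar F_\iota\otimes\bar F_\iota}\ge\lambda/2$.

\step{Existence.} Let $\bar F(\zeta)=\sum_\iota\zeta_\iota\bar F_\iota$ and $z(y)=(y^*\bar F_\iota y)_\iota$. We have $\sum_\iota\bar F_\iota\otimes\bar F_\iota=\E[\bar F(\zeta)\otimes\bar F(\zeta)]$. By (\ref{eq:bcy}) and (\ref{eq:nck}), the value of this matrix in $\tau$ is at least
$$\lambda/2-C\theta\sqrt{\log^3(2R)/B}\ge\lambda/4,$$
provided that $C_A$ is large. Hence $\ip{z(y),z(y')}\ge\lambda/4$ for some complex unit vectors $y,y'$, and one of them has $\|z\|\ge\sqrt\lambda/2$. Passing to its real or imaginary part, we obtain by convexity a real unit vector $y_0$ with $\|z(y_0)\|\ge\sqrt\lambda/2$.

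\step{Search.} Put $z_0=z(y_0)/\|z(y_0)\|$, and write $\zeta=sz_0+\zeta'$ with $\zeta'\perp z_0$. By (\ref{eq:nck}), the event
$$\|\bar F(\zeta')\|\le\nu:=C\sqrt{\theta\log(2R)}$$
has probability at least $1/2$. Independently, $s\ge8\nu/\sqrt\lambda$ with probability $(2R)^{-O(A^2)}$. Suppose that both events occur, and let $y$ be a top unit eigenvector of $\bar F(\zeta)$. Then
$$s\|z(y)\|+\nu\ge y^T\bar F(\zeta)y\ge y_0^T\bar F(\zeta)y_0\ge s\sqrt\lambda/2-\nu>0.$$
Thus $\|z(y)\|\ge\sqrt\lambda/4$. Since the eigenvalue is positive, $Py=y$, and so $z(y)=(y^TF_\iota y)_\iota$.

The matrix $\sW$ determines $\sN$, the distribution of $\bar F(\zeta)$, and the objective $\sum_\iota(y^TF_\iota y)^2$. The algorithm tries each of the at most $R$ possibilities for $P$, draws $(2R)^{O(A^2)}$ samples for each, and returns the best eigenvector. \qed

\section{Proof of Proposition \ref{prop:compress}}\label{app:compress}
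We use a hierarchical singular value decomposition~\cite{Gr10}; a related recursive compression appears in~\cite{BM26}. Let $\varepsilon=e^{-10L^2}$ and $R_0=\lceil2K\Lambda_0^{j+1}/(\delta\varepsilon)\rceil$. Fix a tuple $S$ of $j+1$ distinct leaves, and let $S_\nu$ be the set of its leaves below the vertex $\nu$.

We define $H_\nu\subseteq\cZ^{\otimes S_\nu}$ from the bottom up. At a leaf, and whenever $S_\nu=\emptyset$, take the whole space. Otherwise, let $\nu'$ and $\nu''$ be the children of $\nu$. Compress $\sigma_{S_\nu}$ to $H_{\nu'}\otimes H_{\nu''}$, and let $H_\nu$ be spanned by its top $R_0$ eigenvectors, or by all of them if there are fewer.

Compression does not increase eigenvalues. By Proposition~\ref{prop:tree}(c), the discarded ones therefore sum to at most
$$\left(\tr\sigma_{S_\nu}^{1/2}\right)^2/R_0\le\varepsilon/(2K).$$
Hence the mass of $\sigma_{S_\nu}$ outside $H_\nu$ exceeds the sum of the corresponding masses at $\nu'$ and $\nu''$ by at most $\varepsilon/(2K)$. Taking $H_S=H_{\rm root}$, with the tensor factors ordered as in $S$, we lose mass at most $\varepsilon$. The one--block marginal of $\rho_0$ is a mixture of the states $\sigma_S$, so $\ip{I-P_H}\le\varepsilon$. Moreover, $R\le K^{j+1}R_0\le ne^{O(L^3)}$.

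We store only the inclusions $H_\nu\subseteq H_{\nu'}\otimes H_{\nu''}$. Every required quantity is then a contraction along the tree. This applies to the compressions of the $\sigma_{S_\nu}$, the entries $\hE[(y_1^TF^Sy_2)(y_3^TF^{S'}y_4)]$ of the compression of $\sW$, and the one--leaf marginals of a vector in $H_S$. It also applies to $\tau_2$, and hence gives $\Pi$ and $B_\tau$. In each case, the partial result at a vertex $\nu$ is a polynomial of bounded degree in $a_\nu$. Its coefficients are arrays with a bounded number of indices, each taking at most $\max\{R_0,n^{2r}\}$ values. A single pass from the leaves to the root thus takes time $(nR_0)^{O(1)}$. There are at most $K^{2j+2}=e^{O(L^3)}$ pairs $(S,S')$, which gives the stated running time. \qed

\end{document}
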